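# Connected sums of arbitrarily many irregular surfaces: Yamabe invariants and minimal genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Yamabe invariant of a connected sum of surfaces of general type was known for at most four summands, under congruence conditions. We compute it for any number of summands, with no congruence conditions, when each summand has a finite cover with $b_1>0$. We also prove the Thom conjecture for connected sums of curves in irregular, non-ruled Kähler surfaces, provided the Albanese maps do not contract the curves. The method is to pass to a large finite cover and fuse the summands into one symplectic manifold, using surgeries that affect a vanishing proportion of the cover.

## 1. Introduction

Manifolds are smooth, closed, connected and oriented unless stated otherwise. Complex surfaces carry the complex orientation. For a 4-manifold $M$, let $\mathcal Y(M)$ be its Yamabe invariant, and put
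$$c(M)=2\chi(M)+3\sigma(M),\qquad \mathcal I_s(M)=\inf_g\int_M s_g^2\,d\mu_g .$$
Then $\mathcal I_s=\mathcal Y^2$ when $\mathcal Y\le0$, and $\mathcal I_s=0$ otherwise. Kobayashi's inequality [Ko] says that $\mathcal I_s$ is subadditive under connected sum. We study the problem of whether it is additive on complex surfaces.

### Previous results

- LeBrun [L1, L2] proved $\mathcal I_s(X)=32\pi^2c_1^2(X^{\min})$ for a surface $X$ of general type with minimal model $X^{\min}$. Petean [Pe] added summands $S^1\times S^3$.
- Ishida and LeBrun [IL] proved additivity for at most **four** minimal surfaces with $b_1=0$ and $b^+\equiv3\pmod4$. Four summands require a further congruence.
- Ishida and Sasahira [IS] allowed $b_1>0$ for at most **three** summands, again under congruences. Their result covers products $\Sigma_g\times\Sigma_h$ of curves of odd genera. Baykur and Ishida [BI] constructed many more summands to which the lower bound applies.
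- Ishida, Matsuo and Nakamura [IMN] treated **one** Kähler surface with $b^+\ge2$, summed with any number of manifolds $S^2\times\Sigma_g$. They also showed that sums of Enriques surfaces have $\mathcal Y=0$.

The limits on the number of summands come from the Bauer–Furuta invariant, which is nilpotent under connected sum (see [FKM] for $b_1=0$).

Two recent announcements give bounds of a different kind. The inequality of [OA] bounds $\mathcal I_s$ below by a dimensional constant times the simplicial volume, which vanishes for many surfaces considered here. Exotic spheres whose connected sums have negative Yamabe invariant have also been announced; see the account in [AP]. To my knowledge, even $\mathcal Y\big((\Sigma_2\times\Sigma_2)\#(\Sigma_2\times\Sigma_2)\big)$ has not been computed.

### New results

Let $\mathcal C$ be the class consisting of:

1. all compact complex surfaces, not of class VII, that have a finite cover with $b_1>0$;
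2. all compact quotients of the ball or bidisc that contain a closed, immersed, totally geodesic complex curve.

**Theorem A.** *Let $k\ge1$ be arbitrary and let $X_1,\dots,X_k\in\mathcal C$. Let $N$ satisfy $b^+(N)=0$ and $\mathcal Y(N)\ge0$. Put $M=X_1\#\cdots\#X_k\#N$. Then*
$$\mathcal I_s(M)=\sum_i\mathcal I_s(X_i)=32\pi^2v,\qquad v=\sum_{X_i\text{ of general type}}c_1^2(X_i^{\min}).$$
*In particular, if some $X_i$ is of general type, then $\mathcal Y(M)=-4\pi\sqrt{2v}$.*

For example, $\mathcal Y\big(\#_k(\Sigma_2\times\Sigma_2)\big)=-16\pi\sqrt k$ for every $k$.

**Corollary B.** *Let $X_1,\dots,X_k\in\mathcal C$ be minimal of Kodaira dimension $\ge0$, with $v=\sum c_1^2(X_i)>0$. Let $b^+(N)=0$. Suppose that $M=X_1\#\cdots\#X_k\#N$ admits an Einstein metric, or a normalized Ricci flow on $[0,\infty)$ with uniformly bounded scalar curvature. Then*
$$12(k-1)+12b_1(N)+3b_2(N)\le v\qquad\text{and}\qquad 2\chi(M)-3\sigma(M)\ge v/3 .$$
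*In particular, no connected sum of two or more ball quotients from $\mathcal C$ admits such a metric or flow.*

The same construction gives a sharp genus bound.

**Theorem C.** *Let $(X_i,\omega_i)$, $1\le i\le k$, be compact Kähler surfaces of Kodaira dimension $\ge0$, with canonical classes $K_i$. Let $A_i\in H_2(X_i;\mathbb Z)$ satisfy $[\omega_i]\cdot A_i>0$. Suppose that $\langle[\alpha_i\wedge\bar\alpha_i],A_i\rangle\ne0$ for some holomorphic 1-form $\alpha_i$ on $X_i$. Then every connected embedded surface $\Sigma\subset X_1\#\cdots\#X_k$ representing $A_1+\dots+A_k$ satisfies*
$$g(\Sigma)\ \ge\ \sum_{i=1}^k\Big(1+\tfrac12\big(A_i^2+K_i\cdot A_i\big)\Big).$$
*In particular, if $C_i\subset X_i$ are smooth connected complex curves not contracted by the Albanese maps, then $C_1\#\cdots\#C_k$ minimizes genus in its homology class.*

By the Hodge index theorem, the condition on $C_i$ holds whenever $b_1(X_i)>0$ and $C_i^2>0$.

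For $k=1$, the assertion about curves follows from the symplectic Thom conjecture [OS1]. For $k\ge2$, the Bauer–Furuta adjunction inequalities [FKMM, IS, MMP] apply only when that invariant is nonzero. Even then they give $\sum g(C_i)-(k-1)$ rather than $\sum g(C_i)$.

The method needs finite covers of unbounded degree. It does not decide additivity for long sums of simply connected surfaces.

### The idea

Baykur and Ishida [BI] perform surgery along product Lagrangian tori. This preserves $\chi$, $\sigma$ and the existence of a symplectic form, and it produces summands whose connected sums obey LeBrun's curvature estimates.

We use the same tori to join the summands to one another. The result is one symplectic manifold summed with a manifold having $b^+=0$, so nilpotence no longer intervenes. For a given metric, the surgery adds an uncontrolled amount of curvature. However, in a cover of degree $n$ it need only be performed in one sheet. The error per sheet is therefore $O(1/n)$.

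## 2. Results used

**(F1)** For a compact complex surface $X$ not of class VII, $\mathcal I_s(X)=32\pi^2c_1^2(X^{\min})$ if $X$ is of general type, and $\mathcal I_s(X)=0$ otherwise. If $X$ has Kodaira dimension $\ge0$, it has no metric of positive scalar curvature [L1, L2, AL]. Also $\mathcal I_s(Y\#Y')\le\mathcal I_s(Y)+\mathcal I_s(Y')$ for all 4-manifolds [Ko], [IL, Prop. 13].

**(F2) Symplectic sum** [Go]. Let two symplectic 4-manifolds contain connected symplectic surfaces of equal genus, equal area and opposite self-intersection. Their fibre sum, for any orientation-reversing identification of the normal bundles, is symplectic. The form agrees with the given ones outside prescribed neighbourhoods of the surfaces. Equal area can always be arranged by rescaling one form.

When $b^+(Y)\ge2$, we regard the Seiberg–Witten invariant as a homomorphism
$$SW_{Y,\mathfrak s}:\mathbb A(Y)=\Lambda^*H_1(Y)\otimes\mathbb Z[U]\longrightarrow\mathbb Z .$$
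We call $\mathfrak s$ *basic* if this homomorphism is nonzero.

**(F3) Taubes** [Ta]; see also [OS1]. Let $(Z,\omega)$ be symplectic with $b^+\ge2$. Let $\mathfrak s_0$ be the canonical spin$^c$ structure, so $c_1(\mathfrak s_0)=-K_Z$. Then $SW_{Z,\mathfrak s_0}(1)=\pm1$, and every basic $\mathfrak s$ satisfies $c_1(\mathfrak s)\cdot[\omega]\ge-K_Z\cdot[\omega]$.

**(F4) Surgery formula** [OS2, Prop. 2.2]. Suppose $b^+(Y)\ge2$. Let $Y'$ be obtained by surgery on a null-homologous 2-sphere in $Y$, and let $\gamma$ be the new core circle. For corresponding spin$^c$ structures, $SW_{Y',\mathfrak s'}(x\gamma)=\pm SW_{Y,\mathfrak s}(x)$ for all $x\in\mathbb A(Y)$.

**(F5) Ozsváth–Szabó relation** [OS2, Thm. 1.7]. Suppose $b^+(Y)\ge2$, and let $\iota:S\hookrightarrow Y$ be a connected surface of positive genus. Suppose $H_1(S)$ has a symplectic basis $\{p_j,q_j\}$ such that $\iota_*p_1,\dots,\iota_*p_r$ vanish in $H_1(Y;\mathbb R)$. Let $y\in\mathbb A(S)$ have degree $r$, and put
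$$\kappa=-\langle c_1(\mathfrak s),[S]\rangle+[S]^2 .$$
If $\kappa\ge0$ and $\kappa+2r>2g(S)-2$, there is $y'\in\mathbb A(S)$ such that
$$SW_{Y,\mathfrak s}(x\,\iota_*y)=SW_{Y,\mathfrak s-PD[S]}(x\,\iota_*y')\quad\text{for all }x\in\mathbb A(Y).$$

We treat two curvature integrals together:
$$E_1(g)=\frac1{32\pi^2}\int s^2\,d\mu,\qquad E_2(g)=\frac1{72\pi^2}\int\big(s-\sqrt6\,|W^+|\big)^2d\mu .$$
The next lemma is known (compare [IL, IMN]). We recall the argument.

**Lemma 1.** *If $Z$ is symplectic with $b^+(Z)\ge2$, and $b^+(N)=0$, then every metric $g$ on $Z\#N$ satisfies $E_1(g),E_2(g)\ge c(Z)$.*

*Proof.* Surger circles representing a basis of $H_1(N)/\text{torsion}$. This gives $N_0$ with $b_1=b^+=0$. By Donaldson's theorem its intersection form has a diagonal basis. Let $e$ be the sum of that basis.

By (F3) and the generalized blow-up formula [Fr, Cor. 14.1.1], both classes $-K_Z\pm e$ are basic on $Z\#N_0$. By (F4) they are basic on $Z\#N$.

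LeBrun's estimates [L3], [IL, §2] say that $E_1(g),E_2(g)\ge(a^+)^2$ for every basic class $a$, where $a^+$ is its self-dual harmonic part. Averaging over the two signs gives
$$E_j(g)\ge(K_Z^+)^2+(e^+)^2\ge K_Z^2=c(Z).\qquad∎$$

## 3. Surgery in one sheet

A *patch* for a 4-manifold $X$ is a pair $(U,U')$. Here $U\subsetneq X$ is a compact connected submanifold of codimension zero, and $U'$ is a compact connected oriented 4-manifold with an identification $\partial U'=\partial U$.

Let $\tilde X\to X$ be a connected cover of degree $n$, with a chosen diffeomorphic lift $\tilde U$ of $U$. The *patched cover* is
$$\tilde X'=(\tilde X\setminus\operatorname{int}\tilde U)\cup U' .$$
Only one lift is replaced. Additivity of the Euler characteristic and signature gives
$$c(\tilde X')=n\,c(X)+\delta,\tag{1}$$
where $\delta$ depends only on the patch.

**Definition.** $X$ is *patchable* if there exist a patch $(U,U')$ and disjoint oriented tori $T^+,T^-\subset\operatorname{int}U'$ with trivial normal bundles, such that the following holds. There are patched covers $\tilde X'$, with $n$ arbitrarily large, carrying symplectic forms that induce the given orientation and are positive on $T^\pm$. We call $X$ *virtually patchable* if some finite cover is patchable.

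**Theorem 2.** *Let $X_1,\dots,X_k$ be virtually patchable, with $k\ge1$. Let $R_1,\dots,R_l$ be $S^2$-bundles over oriented surfaces of positive genus, with $l\ge0$. Let $b^+(N)=0$. Then every metric $g$ on*
$$M=X_1\#\cdots\#X_k\#R_1\#\cdots\#R_l\#N$$
*satisfies $E_1(g),E_2(g)\ge\sum_i c(X_i)$.*

*Proof.* Let $E$ be either functional. Its integrand is local and nonnegative.

**Step 1: covers of connected sums.** Write a connected sum $Y_1\#\cdots\#Y_t$ as $P\cup\bigsqcup Y_j^\circ$. Here $P$ is $S^4$ minus $t$ balls, and $Y_j^\circ$ is $Y_j$ minus a ball.

Suppose we have connected covers $\tilde Y_j\to Y_j$ of degrees $n_j$, and a common multiple $D$ of these degrees. Take $D/n_j$ copies of $\tilde Y_j$ and remove all lifts of the ball. This leaves $D$ boundary spheres for each $j$. Gluing in $D$ copies of $P$ gives a possibly disconnected cover of degree $D$.

A component of degree $D'$ contains exactly $D'/n_j$ copies of $\tilde Y_j$. It is the connected sum of these pieces and some copies of $S^1\times S^3$.

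Apply this to patchable covers of the $X_i$ and trivial covers of the other summands. On a component of degree $D'$, both sides of the desired inequality are multiplied by $D'$. The new summands $S^1\times S^3$ can be absorbed into $N$. We may therefore assume that every $X_i$ is patchable.

**Step 2: ruled summands.** For $R_j$, use the patch $(S^2\times D^2,\ D^3\times S^1)$ at a fibre. It lifts to every cover $\tilde R_j$ pulled back from the base.

The bundle $\tilde R_j$ has a section, so the meridian of the fibre is null-homologous in the fibre complement. Thus patching preserves $b_1$ and lowers $\chi$ by $2$. Since $b_2(\tilde R_j)=2$, we get $b_2(\tilde R_j')=0$.

**Step 3: fixed metrics.** Place the connected-sum balls away from the patches, and fix the metric $g$. On each replacement piece $U'$, choose a metric that extends $g$ smoothly across $\partial U$.

Near each torus $T^\pm$, require this metric to be one fixed product metric on $T^2\times D^2$. The torus factor is flat, and the disc has a cylindrical collar. Also fix a metric on an elliptic K3 surface that has this form near one regular fibre. Fibre sums along these tori can now be made isometrically, by deleting the inner discs and matching the collars.

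All these choices precede the choice of covers. Below, $C$ denotes constants depending only on these choices.

**Step 4: fusion.** Given $n$, choose covers of the $X_i$ as in the definition, and covers of the $R_j$ as in Step 2, all of degree at least $n$. Use the trivial cover of $N$. Step 1 gives a cover $\tilde M\to M$ of some degree $D\ge n$. The number $m$ of pieces lying over the $X_i$ and $R_j$ satisfies
$$m\le(k+l)D/n .$$

Patch each of these $m$ pieces once. List all the patched pieces lying over the $X_i$ in a row. Fibre sum $T^+$ in each piece to $T^-$ in the next, and fibre sum the last $T^+$ to the fibre of the K3 surface. Call the result $M'$. By Step 3, it has a metric $g'$ with
$$E(g')\le D\,E(g)+C(m+1).\tag{2}$$

Let $Z$ be the manifold obtained by the same fibre sums from the closed patched covers and the K3 surface. By (F2), after successively rescaling the forms, $Z$ is symplectic. It contains the complement of a fibre in K3, so $b^+(Z)\ge2$. Torus sums add $\chi$ and $\sigma$, and $c(K3)=0$. Hence (1) gives
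$$c(Z)\ge D\sum_i c(X_i)-Cm.\tag{3}$$

Every component of $\tilde M$ contains a piece over $X_1$, so $M'$ is connected. The modifications avoid the connected-sum necks. Therefore $M'\cong Z\#N'$, where $N'$ is a connected sum of copies of $N$, of the $\tilde R_j'$, and of $S^1\times S^3$. In particular, $b^+(N')=0$.

Lemma 1, together with (2) and (3), now gives
$$E(g)\ge\sum_i c(X_i)-\frac{C(2m+1)}D\ge\sum_i c(X_i)-\frac{C(2k+2l+1)}n .$$
Let $n\to\infty$. ∎

## 4. Constructing patches

**Proposition 3.** *Let $(X,\omega)$ be a symplectic 4-manifold. Suppose it contains a connected symplectic surface $F$ of genus $h\ge1$, with $F^2\ge2-2h$, that lifts to connected covers of arbitrarily large degree. Then $X$ is patchable.*

*Proof.* On $T^4=(\mathbb R/\mathbb Z)^4$ take $\omega_0=dx_1\wedge dx_2+dx_3\wedge dx_4$. Consider the tori
$$V=\{x_1=x_2=0\},\qquad H_j=\{(x_3,x_4)=(j/h,0)\}\quad(1\le j<h),$$
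$$T^\pm=\{x_2=\tfrac12,\ x_4=\pm\tfrac14\}.$$
Symplectically smooth the double points of $V\cup\bigcup H_j$. This gives a connected symplectic surface $G$ of genus $h$ and square $2h-2$.

The product tori $T^\pm$ are Lagrangian and disjoint from $G$. For small $\varepsilon>0$, the form $\omega_0+\varepsilon\,dx_1\wedge dx_3$ is symplectic and makes $G$, $T^+$ and $T^-$ symplectic.

Make $2h-2+F^2$ small blow-ups at points of $G$. Call the resulting manifold $Q$. The proper transform, still denoted $G$, has square $-F^2$.

Let $U$ be a tubular neighbourhood of $F$. Form the symplectic sum of $X$ and a rescaled $Q$ along $F$ and $G$. By (F2), it has the form $(X\setminus\operatorname{int}U)\cup U'$, with symplectic form equal to $\omega$ near $X\setminus\operatorname{int}U$. The tori $T^\pm\subset U'$ remain symplectic.

Whenever $F$ lifts to a cover, so does $U$. The pull-back of $\omega$ and the fixed form on $U'$ then define a symplectic form on the patched cover. ∎

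For use in §6, consider the tori $B_q=\{(x_3,x_4)=q\}$ with $q$ near $(0,0)$. Choose the smoothings and blow-ups away from them. They are pairwise disjoint, miss $T^\pm$, and each meets $G$ once transversely.

The next lemma finds the surface $F$ in an irregular Kähler surface, even when there is no holomorphic fibration. It adapts Tischler's rational approximation argument [Ti].

**Lemma 4.** *Let $(X,\omega)$ be a compact Kähler surface of Kodaira dimension $\ge0$, and let $\alpha\ne0$ be a holomorphic 1-form. There are a primitive class $a\in H^1(X;\mathbb Z)$ and a connected symplectic surface $F\subset X$ such that*
$$g(F)\ge1,\qquad F^2=0,\qquad a|_F=0 .$$
*If $A\in H_2(X)$ satisfies $\langle[\alpha\wedge\bar\alpha],A\rangle\ne0$, we may also arrange that $\langle a\cup b,A\rangle\ne0$ for some $b\in H^1(X;\mathbb Q)$.*

*Proof.* The form $\alpha$ is closed. Write $\alpha=u+iw$ with $u,w$ real, and let $\mathcal Z$ be its zero set. Since $i\alpha\wedge\bar\alpha=2u\wedge w$, we have
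$$u\wedge w\wedge\omega>0\quad\text{on }X\setminus\mathcal Z.\tag{4}$$
Integrating shows that $[u]\neq0$.

First, $\alpha$ is exact near $\mathcal Z$. At $p\in\mathcal Z$, take the local holomorphic primitive vanishing at $p$. Its differential vanishes on $\mathcal Z$, so it is constant on each local irreducible component of $\mathcal Z$. It therefore vanishes on $\mathcal Z$ near $p$. These normalized germs are compatible, and they define a primitive on a neighbourhood of the compact set $\mathcal Z$.

Inside that neighbourhood, choose a compact smooth domain $O$ with $\mathcal Z\subset\operatorname{int}O$. If $\mathcal Z$ is empty, take $O$ empty. The classes $[u]$ and $[w]$ lie in
$$\ker\big(H^1(X;\mathbb R)\to H^1(O;\mathbb R)\big).$$
This kernel is defined over $\mathbb Q$, and it has a basis represented by closed forms vanishing on $O$. Add small linear combinations of these forms to $u$ and $w$, obtaining closed forms $u',w'$ with rational periods.

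On $O$ nothing has changed. On the compact set $X\setminus\operatorname{int}O$, inequality (4) is an open condition. So (4) holds for $u',w'$ if the perturbation is small. We can likewise preserve the condition $\langle[u']\cup[w'],A\rangle\ne0$.

Integrating a suitable integer multiple of $(u',w')$ gives a map $X\to T^2$. By (4), it is a submersion off $\mathcal Z$, and $\omega$ is nondegenerate on the kernel of its differential there. Its image has nonempty interior, so by Sard's theorem it contains a regular value. Let $F$ be a component of that fibre.

Then $F$ is symplectic, has trivial normal bundle, and satisfies $u'|_F=0$. Let $a$ be a primitive integral multiple of $[u']$, and let $b=[w']$.

If $F$ were a sphere, McDuff's theorem [Mc] would make $X$ diffeomorphic to a rational or ruled surface. Such a manifold has positive scalar curvature, contradicting (F1). ∎

**Proposition 5.** *Every minimal $X\in\mathcal C$ of Kodaira dimension $\ge0$ is virtually patchable.*

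*Proof.* There are three cases.

*Kähler surfaces having a cover with $b_1>0$.* Pass to that cover, which has a nonzero holomorphic 1-form. The surface $F$ of Lemma 4 lifts to the connected cyclic covers defined by $a$ modulo $n$, for all $n$. Apply Proposition 3.

*Non-Kähler surfaces.* Here $b_1$ is odd and the Kodaira dimension is $0$ or $1$. A finite cover is a torus bundle over an oriented surface of positive genus [AL, Introduction and §1]. Pass to this cover.

Let $U$ be a neighbourhood of a fibre. Let $U'$ be the complement of a neighbourhood of a regular fibre in an elliptic K3 surface with only nodal singular fibres, glued fibrewise. Let $T^\pm$ be two regular fibres in $U'$.

For covers pulled back from the base, $\tilde X'$ is a Lefschetz fibration. Its fibre is nonzero in real homology. Indeed, the torus bundle over the base minus a disc has a section. The boundary of this section bounds a chain in the simply connected manifold $U'$. The resulting 2-cycle meets a fibre outside $U'$ exactly once.

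By Gompf's theorem [GS, Thm. 10.2.18], a Lefschetz fibration with homologically essential fibre has a symplectic form with symplectic fibres. This proves patchability.

*Quotients containing a totally geodesic curve.* Write $X=\Gamma\backslash\mathcal B$. After passing to a subgroup of index at most two, $\Gamma$ lies in the identity component of $\operatorname{Aut}\mathcal B$, which is a linear group. Let $\Delta\subset\mathcal B$ be a lift of the curve and $\Lambda\subset\Gamma$ its stabilizer.

The group $\Lambda$ is the intersection of $\Gamma$ with a real algebraic subgroup. It is therefore an intersection of finite-index subgroups [Be, Lemme principal]. It has infinite index, since it is a surface group and $\Gamma$ has cohomological dimension four.

By Scott's criterion [Sc], the compact curve $F=\Lambda\backslash\Delta$ embeds in a finite cover of $X$. It lifts to further covers of arbitrarily large degree. Let $h\ge2$ be its genus. In the ball, $F^2=1-h$. In the bidisc, $\Delta$ is a factor or a diagonal, so $F^2=0$ or $F^2=2-2h$. Proposition 3 applies in each case. ∎

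## 5. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** By (F1),
$$\mathcal I_s(M)\le\sum_i\mathcal I_s(X_i)=32\pi^2v .$$

For the reverse inequality we may assume $v>0$. Write each $X_i$ as a minimal model summed with copies of $\overline{\mathbb{CP}}{}^2$, and absorb these copies into $N$. This preserves $b^+(N)=0$.

No member of $\mathcal C$ is rational or of class VII. By the Enriques–Kodaira classification, each minimal model is either an $S^2$-bundle over a curve of positive genus or has Kodaira dimension $\ge0$. In the second case it is virtually patchable by Proposition 5. In that case also $c=c_1^2$ vanishes unless the surface is of general type. Theorem 2 gives $E_1(g)\ge v$ for every metric $g$. ∎

**Proof of Corollary B.** Proposition 5 and Theorem 2 give $E_1(g),E_2(g)\ge v$ for every metric. In particular, $\mathcal Y(M)<0$.

Either hypothesis provides a sequence of metrics whose trace-free Ricci tensors satisfy $\int|\mathring r|^2d\mu\to0$. This is immediate for an Einstein metric. Along a normalized Ricci flow the volume is constant, and
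$$\min s_{g(t)}\le\mathcal Y(M)\operatorname{Vol}^{-1/2}<0 .$$
Together with the bound on $|s|$, this implies $\int_0^\infty\!\int_M|\mathring r|^2d\mu\,dt<\infty$ by [FZZ]; see [BI, §3.2].

Now use the identities
$$2\chi\pm3\sigma=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W^\pm|^2-\frac{|\mathring r|^2}2\Big)d\mu$$
and the Cauchy–Schwarz inequality
$$\frac{s^2}{24}+2|W^+|^2\ge\frac1{27}\big(s-\sqrt6|W^+|\big)^2 .$$
In the limit they give $c(M)\ge2v/3$ and $2\chi(M)-3\sigma(M)\ge v/3$. The first stated inequality follows because
$$c(M)=v-4(k-1)-4b_1(N)-b_2(N).$$

A ball quotient has $2\chi-3\sigma=c_1^2/3$. A sum of $k$ ball quotients therefore has $2\chi-3\sigma=v/3-4(k-1)$. This violates the second inequality when $k\ge2$. ∎

## 6. Proof of Theorem C

The covering construction creates many summands $S^1\times S^3$. They did not affect the curvature estimate. Here they supply the extra $k-1$ in the genus.

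Put $M=X_1\#\cdots\#X_k$ and $\tau=\sum_i(A_i^2+K_i\cdot A_i)$. We must prove
$$2g(\Sigma)-2\ge\tau+2(k-1).\tag{5}$$

Choose $F_i,a_i,b_i$ by Lemma 4, with $\langle a_i\cup b_i,A_i\rangle\ne0$. Products of degree-one classes from different summands vanish. Hence the restrictions $a_1|_\Sigma,\dots,a_k|_\Sigma$ are linearly independent and span an isotropic subspace of $H^1(\Sigma;\mathbb R)$. Thus $g(\Sigma)\ge k$, which proves (5) if $\tau\le0$. Assume from now on that $\tau>0$.

### Step 1: the fused cover and its surface

Let $d$ be a large prime. Let $M_d\to M$ be the cyclic cover defined by $a=\sum a_i$ modulo $d$. It consists of one punctured connected cover $X_{i,d}^\circ$ of each $X_i$, together with $d$ copies of $P$, the 4-sphere minus $k$ balls. Since $a|_\Sigma\ne0$, the preimage $\Sigma_d$ of $\Sigma$ is connected for large $d$.

Use the patches $(U_i,U_i')$ of Proposition 3. Fibre sum $U_1',\dots,U_k'$ and a K3 surface in a row along their tori. This gives a manifold with boundary $W$, independent of $d$.

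Replace one lift of each $U_i$ in $M_d$ by the single piece $W$. As in §3, the result is
$$M_d'\cong Z_d\,\#\,\ell(S^1\times S^3),\qquad\ell=d(k-1),$$
where $(Z_d,\Omega_d)$ is symplectic and $b^+(Z_d)\ge2$. The form $\Omega_d$ is independent of $d$ on $W$. Elsewhere it is the pull-back of $\lambda_i\omega_i$, for constants $\lambda_i>0$ independent of $d$. We identify the second homology, second cohomology and spin$^c$ structures of $M_d'$ with those of $Z_d$.

After an isotopy, $\Sigma$ meets each $U_i$ in finitely many normal discs. We may place these over any prescribed distinct points of $F_i$. Choose them to match distinct tori $B_q$ from §4. In the patched lifts, replace each disc by the corresponding punctured torus, suitably oriented. This gives a connected surface $S_d\subset M_d'$, whose part in $W$ is independent of $d$.

As $d\to\infty$,
$$\begin{aligned}
2g(S_d)-2&=d\,(2g(\Sigma)-2)+O(1),\\
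[S_d]^2+K_{Z_d}\cdot[S_d]&=d\,\tau+O(1),\\
[\Omega_d]\cdot[S_d]&=d\sum_i\lambda_i[\omega_i]\cdot A_i+O(1).
\end{aligned}\tag{6}$$

The first line follows by counting Euler characteristics. For the self-intersection, pull back a generic normal section of $\Sigma$ and extend it over the fixed part in $W$. For the other terms, use the symplectic forms and curvature forms of the canonical bundles. Choose the latter to be pulled back outside $W$ and fixed on $W$. Modify these forms by exact forms so that they vanish near the connected-sum balls. In every case the count or integral differs from $d$ times its value downstairs only in the fixed patches.

### Step 2: the surface carries almost all the new loops

Let $L'\subset H^1(M_d';\mathbb Q)$ be spanned by the Poincaré duals of the neck 3-spheres. This is the summand $H^1(\#_\ell\,S^1\times S^3;\mathbb Q)$. Let $r$ be the rank of the restriction $L'\to H^1(S_d;\mathbb Q)$.

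**Claim.** *For all sufficiently large primes $d$, we have $r\ge(k-1)(d-1)$.*

Let $L\subset H^1(M_d;\mathbb C)$ be spanned by the duals of the same spheres. By Mayer–Vietoris, $L$ consists of the classes vanishing on every $X_{i,d}^\circ$. The degree-one map $S_d\to\Sigma_d$ that collapses the new handles is injective on $H^1$, and it is the identity near the necks. So $r$ equals the rank of $L\to H^1(\Sigma_d;\mathbb C)$.

Let $R$ be a wedge of $k$ circles. Choose $f:M\to R$ that sends $P$ to the base point and sends $X_i^\circ$ to the $i$-th circle by a map representing $a_i$. It lifts to $M_d\to R_d$, where $R_d$ is the corresponding cyclic cover.

For $t\in\mathbb C^*$, let $\mathbb C_t$ be the local system on $R$ with monodromy $t$ around every circle. The nontrivial eigenspaces of the deck group on $H^1(R_d;\mathbb C)$ are the groups $H^1(R;\mathbb C_\zeta)$, where $\zeta^d=1$ and $\zeta\ne1$. Each has dimension $k-1$.

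The preimage in $R_d$ of each circle of $R$ is a single invariant circle. These eigenspaces therefore vanish on it, and so they pull back into $L$. It suffices to show that
$$H^1(R;\mathbb C_t)\longrightarrow H^1(\Sigma;f^*\mathbb C_t)\tag{7}$$
is injective for all but finitely many $t$.

A crossed homomorphism $\pi_1R\to\mathbb C_t$ is determined by its vector $z\in\mathbb C^k$ of values on the free generators. Fix generators $\gamma_j$ of $\pi_1\Sigma$. The values of its pull-back on the $\gamma_j$ are given by $J(t)z$, where $J(t)$ is a matrix of Laurent polynomials.

We have $J(1)=(a_i(\gamma_j))_{j,i}$, which has rank $k$. Hence $J(t)$ is injective outside a finite set of values of $t$.

For such a $t$, suppose the pull-back is a coboundary, say $\gamma\mapsto(t^{a(\gamma)}-1)w$ with $w\in\mathbb C$. Then
$$J(t)\big(z-(t-1)w\,(1,\dots,1)\big)=0 .$$
So $z=(t-1)w\,(1,\dots,1)$, and the original crossed homomorphism is a coboundary. Thus (7) is injective.

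For large primes $d$, no primitive $d$-th root of unity lies in the exceptional set. Summing over the $d-1$ eigenspaces proves the claim.

### Step 3: the invariants of $M_d'$

Let $e_1,\dots,e_\ell$ be the standard circles in the $S^1\times S^3$ summands. For every spin$^c$ structure $\mathfrak s$ and every $x\in\mathbb A(Z_d)$, (F4) gives
$$SW_{M_d',\mathfrak s}(x\,e_1\cdots e_\ell)=\pm SW_{Z_d,\mathfrak s}(x).\tag{8}$$

The invariant vanishes on any monomial that omits some $e_j$. To see this, reflect both factors of the $j$-th $S^1\times S^3$, and isotope this map to fix the connected-sum ball. The resulting diffeomorphism of $M_d'$ preserves the orientation, $\mathfrak s$ and the monomial. It reverses the homology orientation, so it changes the sign of the invariant.

In particular, every basic spin$^c$ structure on $M_d'$ is basic on $Z_d$.

### Step 4: conclusion

Let $\iota:S_d\hookrightarrow M_d'$ be the inclusion. Degree-one classes vanish on 3-spheres, so $L'\cup H^1(M_d';\mathbb Q)=0$. The Poincaré dual of $\iota^*L'$ is therefore an $r$-dimensional isotropic subspace of $H_1(S_d;\mathbb Q)$ contained in $\ker\iota_*$. A basis of its integral points extends to a symplectic basis of $H_1(S_d;\mathbb Z)$. This is the homological hypothesis of (F5).

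The projection of $\iota_*H_1(S_d;\mathbb Q)$ to the span of $e_1,\dots,e_\ell$ has dimension $r$. Choose $r$ integral classes on $S_d$ with independent projections, and let $y$ be their product. Let $x$ be a product of $\ell-r$ of the $e_j$ that complete these projections to a rational basis. Step 3 and (F3) give
$$SW_{M_d',\mathfrak s_0}(x\,\iota_*y)\ne0 .$$

Put $\kappa=[S_d]^2+K_{Z_d}\cdot[S_d]$. For large $d$, (6) gives $\kappa>0$ and $[\Omega_d]\cdot[S_d]>0$.

Suppose that $\kappa+2r>2g(S_d)-2$. By (F5), $\mathfrak s_0-PD[S_d]$ is basic on $M_d'$, and hence on $Z_d$. But
$$c_1(\mathfrak s_0-PD[S_d])\cdot[\Omega_d]=-K_{Z_d}\cdot[\Omega_d]-2[\Omega_d]\cdot[S_d]<-K_{Z_d}\cdot[\Omega_d],$$
which contradicts (F3). Therefore
$$2g(S_d)-2\ge\kappa+2r\ge\kappa+2(k-1)(d-1).$$
Divide by $d$, use (6), and let $d\to\infty$ through primes. This proves (5).

Finally, let $C_i$ be a smooth connected curve not contracted by the Albanese map. Some holomorphic 1-form $\alpha_i$ restricts nontrivially to $C_i$, so $\int_{C_i}\sqrt{-1}\,\alpha_i\wedge\bar\alpha_i>0$. Also $\int_{C_i}\omega_i>0$. By the adjunction formula, the bound for $A_i=[C_i]$ equals $\sum g(C_i)$. The connected sum of the curves attains it. ∎
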